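# The statistical limits of inverting the Marchenko–Pastur law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the spectrum of a $p\times p$ covariance matrix $\Sigma$, and its weighted traces $\operatorname{tr}\Theta f(\Sigma)$, can be estimated from $n$ Gaussian observations. For the spectrum, the minimax $\ell^1$ error per eigenvalue is of order $\log(1+\sqrt{p/n})/\log p$ for all $n$ and $p$. For weighted traces with $p/n\to c$, we find the local minimax risk up to a factor $n^{o(1)}$, for every symmetric $\Theta$, every analytic $f$ and every population spectrum satisfying a single-bulk condition. For the precision matrix this risk is $n^{-\omega/2}\|\Theta\|_{2/(2-\omega)}$, where the norm is a Schatten norm. Here $\omega=1$ if $c\le1$, and $\omega<1$ is a harmonic measure if $c>1$.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent $N(0,\Sigma)$ vectors in $\mathbb R^p$. Let $\lambda_1\le\dots\le\lambda_p$ be the eigenvalues of $\Sigma$ and $H_\Sigma$ their empirical distribution.

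Bodnar and Parolya [2] computed the limits of weighted traces of pseudo-inverses of the sample covariance matrix, in order to estimate functions of $\Sigma^{-1}$ when $p>n$. The question behind their work is how accurately *any* method can recover $H_\Sigma$ or $\operatorname{tr}\Theta f(\Sigma)$.

### Previous results

*The spectrum.* El Karoui [4] and Ledoit and Wolf [8] gave consistent estimators for $p\asymp n$. Kong and Valiant [6] proved a bound that gives error $O(\log\log n/\log n)$ in this regime, and consistency for $n=p^{1-o(1)}$. For $p\le n$, the sample eigenvalues have error of order $\sqrt{p/n}$. Deitmar [3] gave numerical evidence that $1/\log n$ is a barrier when $p\asymp n$. I know of no earlier matching bounds. The quantum analogue, which has a different observation model, was recently settled; see [1].

*Traces.* Deitmar [3] estimated $p^{-1}\operatorname{tr}f(\Sigma)$ with error $n^{-1+o(1)}$ when $f$ is holomorphic on a sufficiently large set.

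*Rank-one functionals.* Consistent estimators for $p>n$ appear in [5, 7]. Lu [12] found the minimax mean squared error $n^{-\alpha}$ for one regression coefficient when $p/n\to c>1$, in the worst case over a spectral interval. His exponent $\alpha$ is a harmonic measure in a slit disc.

### The whole spectrum

**Theorem 1.** *For all $n\ge1$ and $p\ge2$, with universal constants,*
$$
\inf_{\hat\lambda}\ \sup_{0\preceq\Sigma\preceq I}\ \mathbb E\,\frac1p\sum_{i=1}^p|\hat\lambda_i-\lambda_i|\ \asymp\ \psi_{n,p}:=\frac{\log(1+\sqrt{p/n})}{\log p}.
$$
*The lower bound already holds over $I/2\preceq\Sigma\preceq I$. The upper bound also holds when $X_i=Sg_i$, where $S$ is square, $SS^\top=\Sigma$, and the entries of the $g_i$ are i.i.d. and standardized. Its constant then depends on their fourth moment.*

Thus the rate is exactly $1/\log n$ when $p\asymp n$. A fixed small accuracy $\varepsilon$ requires $p^{1-\Theta(\varepsilon)}$ samples. For every $p\le n$, the sample eigenvalues are suboptimal by a factor of order $\log p$.

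### Weighted traces

Let $p/n\to c\in(0,\infty)$. Fix $J=[a,b]$ with $0<a<b$ and a probability measure $H$ on $J$. Put
$$
F_H(w)=c\int\frac{t^2}{|t-w|^2}\,dH(t),\qquad \Omega=\{w\in\mathbb C:F_H(w)>1\}.
$$
The Marchenko–Pastur equation gives direct access to the Stieltjes transform of $H$ only outside $\Omega$; see [3]. We assume the single-bulk condition
$$
J\subset\Omega. \tag{A}
$$
It holds for all $c$ if $H$ has a density bounded below on $J$. It also holds for $H=\delta_b$ if $c\ge1$, and for every $H$ if $c$ is large.

The function $F_H$ is strictly decreasing in $|\operatorname{Im}w|$ and strictly monotone on each half-line of $\mathbb R\setminus J$. Off $J$ it is real-analytic with nonzero gradient. So under (A), $\Omega$ is bounded by an analytic Jordan curve that is symmetric about $\mathbb R$.

Map $\Omega\setminus J$ conformally and symmetrically onto an annulus $1<|\zeta|<R$, with $J$ corresponding to $|\zeta|=1$, and set $\varphi=(\zeta+\zeta^{-1})/2$. By symmetry $\varphi$ extends across $J$. It maps $\Omega$ conformally onto $E_R$ and $J$ onto $[-1,1]$, where $E_\rho$ is the open ellipse with foci $\pm1$ and semiaxis sum $\rho$. Expand $f$ using the Chebyshev polynomials $T_N$:
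$$
f=\sum_{N\ge0}f_N\,T_N\circ\varphi .
$$

Let $\mathcal M_\varepsilon$ consist of all $\Sigma$ with spectrum in $J$ and Wasserstein distance $W_1(H_\Sigma,H)\le\varepsilon$. For a real symmetric $\Theta$ with singular values $\sigma_1\ge\dots\ge\sigma_p$, define
$$
\mathcal R(\Theta)=\inf_{\hat T}\sup_{\Sigma\in\mathcal M_\varepsilon}\Big(\mathbb E\,|\hat T-\operatorname{tr}\Theta f(\Sigma)|^2\Big)^{1/2},
$$
$$
\Psi_n(\Theta)=\max_{1\le r\le p}\ \sup_{N\ge1}\ r\sigma_r\,|f_N|\min\Big\{1,\frac{R^N}{\sqrt{rn}}\Big\}.
$$

**Theorem 2.** *Assume (A), and let $f$ be real-analytic and nonconstant on $J$. For every $\delta>0$, every sufficiently small fixed $\varepsilon>0$, and all large $n$,*
$$
n^{-\delta}\,\Psi_n(\Theta)\le\mathcal R(\Theta)\le n^{\delta}\,\Psi_n(\Theta)\qquad\text{for all symmetric }\Theta .
$$

We abbreviate a two-sided bound of this form by $\mathcal R\approx\Psi_n$. Write $\|\Theta\|_q=(\sum_r\sigma_r^q)^{1/q}$.

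**Corollary 3.** *Assume (A).*

1. *Let $f$ be as in Theorem 2. Suppose that $|f_N|^{1/N}\to R^{-\omega}$ with $0<\omega<1$, or that $f$ extends holomorphically to $\Omega$ and $\omega=1$. Then*
$$\mathcal R(\Theta)\approx n^{-\omega/2}\|\Theta\|_{2/(2-\omega)} .$$
2. *This applies to $f(t)=1/t$ and $f(t)=\log t$. If $c\le1$, then $\omega=1$. If $c>1$, then $\omega<1$ is the harmonic measure of $\partial\Omega$ in $\Omega\setminus J$, seen from $0$.*
3. *For continuous $f$, the functional $p^{-1}\operatorname{tr}f(\Sigma)$ can be estimated near $H$ at rate $n^{-1+o(1)}$ if and only if $f$ extends holomorphically to $\Omega$. Here "at rate $n^{-1+o(1)}$" means that for each $\delta>0$ there is $\varepsilon>0$ with $\mathcal R(I)\le n^\delta$ for all large $n$.*
4. *If $c\ge1$, Theorem 2 with $H=\delta_b$ also gives the minimax risk over all $\Sigma$ with spectrum in $J$.*

Part 2 has the following consequences for $c>1$.

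- The optimal error for an entry of $\Sigma^{-1}$ is $n^{-\omega/2+o(1)}$. The same holds for a regression noise variance $1/(\Sigma^{-1})_{11}$ and for the scaled minimum portfolio variance $p/(\mathbf 1^\top\Sigma^{-1}\mathbf 1)$.
- The optimal error for $p^{-1}\operatorname{tr}\Sigma^{-1}$ and for $p^{-1}\log\det\Sigma$ is $n^{-\omega+o(1)}$.
- The oracle shrinkage matrix $\sum_i(u_i^\top\Sigma^{-1}u_i)u_iu_i^\top$, built on sample eigenvectors $u_i$, has trace $\operatorname{tr}\Sigma^{-1}$. So no estimator approaches it uniformly faster than $n^{-2\omega-o(1)}$ in the loss $p^{-1}\|\cdot\|_F^2$.

For $H=\delta_b$, the domain $\Omega$ is a disc and $\omega$ is Lu's exponent. It is about $0.44$ when $c=2$ and $b/a=10$.

### Method and scope

The estimators are U-statistics over the $n$ observations, of the kind used in [6, 7, 10]. Pairing polynomial approximation with moment matching goes back to [9]. The functions $T_N\circ\varphi$ appear in [12] for the disc. Chebyshev moment-matched spectra appear in [6], and moment-preserving paths in [11, 14].

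The main new idea is to write *score functions* as U-statistics over the $p$ variables. This gives lower bounds around a general spectrum without evaluating spherical integrals. One variance inequality then controls both the estimators and the scores.

Theorem 2 determines exponents but not logarithmic factors, and its estimator is tuned to $H$. In its own setting, Lu's result is sharp up to constants and allows non-Gaussian data. We do not study running time.

Throughout, $\|\cdot\|$ is the operator norm and $(n)_k=n(n-1)\cdots(n-k+1)$.

## 2. A variance inequality

**Lemma 4.** *Let $W_i=g_ig_i^\top-I_d$, with $g_i$ independent $N(0,I_d)$. Let $\Theta$ and $B$ be complex $d\times d$ matrices, with $B$ diagonal. For complex coefficients $\beta(\mathbf i)$ indexed by $k$-tuples of distinct integers,*
$$
\mathbb E\Big|\sum_{\mathbf i}\beta(\mathbf i)\operatorname{tr}(\Theta W_{i_1}BW_{i_2}\cdots BW_{i_k})\Big|^2\le 6k\|\Theta\|_F^2\big(\|B\|_F^2+2k\|B\|^2\big)^{k-1}\sum_{\mathbf i}|\beta(\mathbf i)|^2 .
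$$

*Proof.* Call the trace $Y_{\mathbf i}$. Tuples with different underlying sets give orthogonal variables. The norm of a Gram matrix is at most its largest absolute row sum. So it suffices to bound $\sum_{\pi\in S_k}|\mathbb E\,Y_{\rm id}\overline{Y_\pi}|$.

Expand over walks $\mathbf v=(v_0,\dots,v_k)\in\{1,\dots,d\}^{k+1}$:
$$
Y_{\rm id}=\sum_{\mathbf v}x(\mathbf v)\prod_{l=1}^k(W_l)_{v_{l-1}v_l},\qquad x(\mathbf v)=\Theta_{v_kv_0}\prod_{l=1}^{k-1}B_{v_lv_l}.
$$
Let $N(\mathbf v,\mathbf v')$ count the ways to permute and reverse the $k$ steps of $\mathbf v$ so as to obtain $\mathbf v'$. This count is symmetric. Put $N(\mathbf v)=\sum_{\mathbf v'}N(\mathbf v,\mathbf v')$. Since $\mathbb E\,W_{uv}W_{u'v'}=\delta_{uu'}\delta_{vv'}+\delta_{uv'}\delta_{vu'}$,
$$
\sum_\pi|\mathbb E\,Y_{\rm id}\overline{Y_\pi}|\le\sum_{\mathbf v,\mathbf v'}|x(\mathbf v)||x(\mathbf v')|N(\mathbf v,\mathbf v')\le\sum_{\mathbf v}|x(\mathbf v)|^2N(\mathbf v).
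$$

View the steps as edges of a multigraph, and add an edge $v_kv_0$ if $v_k\ne v_0$. A vertex $u$ that occurs $m_u$ times in $\mathbf v$ has an even number of half-edges, at most $2m_u$. Any rearrangement of the steps into a walk closes up to an Euler tour of this graph. It is determined by its first half-edge and by the pairing of consecutive half-edges at each vertex. Hence
$$N(\mathbf v)\le2k\prod_u(2m_u-1)!!.$$

Choose $v_0$ and $v_k$ first. They contribute at most $3$ to the product. Then choose $v_1,\dots,v_{k-1}$ in turn. Choosing a vertex already used $m$ times multiplies the product by $2m+1$, and there are at most $k$ earlier uses in total. So each of these $k-1$ sums contributes at most $\|B\|_F^2+2k\|B\|^2$. ∎

## 3. Estimators and scores

### 3.1 U-statistics over observations

For a polynomial $P(z)=\sum_kP_kz^k$ of degree at most $D\le n/2$, define
$$
\hat P=\sum_kP_k\operatorname{avg}\big[X_{i_1}X_{i_1}^\top\cdots X_{i_k}X_{i_k}^\top\big].
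$$
Averages are over ordered tuples of distinct indices, so $\mathbb E\hat P=P(\Sigma)$.

Work in an eigenbasis of $\Sigma$. Put $G=(w-\Sigma)^{-1}$, $B=\Sigma G$ and $\Delta_i=X_iX_i^\top-\Sigma=\Sigma^{1/2}W_i\Sigma^{1/2}$. Substitute $\Sigma+\Delta_i$ into the $k$-th average. The terms with $l$ factors $\Delta$ add up to
$$\sum_{m_0+\dots+m_l=k-l}\operatorname{avg}\big[\Sigma^{m_0}\Delta_{i_1}\Sigma^{m_1}\cdots\Delta_{i_l}\Sigma^{m_l}\big].$$
This is the coefficient of $w^{-1}$ in $w^k\operatorname{avg}[G\Delta_{i_1}G\cdots\Delta_{i_l}G]$. Therefore
$$
\hat P-P(\Sigma)=\sum_{l=1}^D\frac1{2\pi i}\oint P(w)\operatorname{avg}[G\Delta_{i_1}G\cdots\Delta_{i_l}G]\,dw, \tag{1}
$$
where each contour surrounds the spectrum and may depend on $l$. Lemma 4 gives
$$
\mathbb E\big|\operatorname{avg}\operatorname{tr}(\Theta G\Delta_{i_1}G\cdots\Delta_{i_l}G)\big|^2\le\frac{6l}{(n)_l}\|\Sigma^{1/2}G\|^4\|\Theta\|_F^2\big(\|B\|_F^2+2l\|B\|^2\big)^{l-1}. \tag{2}
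$$

For the trace, put $V_l(w)=\operatorname{avg}\operatorname{tr}(BW_{i_1}\cdots BW_{i_l})$. By cyclicity, the trace of the average in (1) is $-V_l'/l$. Integration by parts and Lemma 4 give
$$
\operatorname{tr}\hat P-\operatorname{tr}P(\Sigma)=\sum_{l=1}^D\frac1{2\pi il}\oint P'V_l\,dw,\qquad
\mathbb E|V_l|^2\le\frac{6l}{(n)_l}\|B\|_F^2\big(\|B\|_F^2+2l\|B\|^2\big)^{l-1}. \tag{3}
$$

### 3.2 U-statistics over variables

Let $\Sigma=O\operatorname{diag}(\lambda_i)O^\top$ be positive definite, with eigenvalues now in any order. The $p\times n$ data matrix is $X=O\operatorname{diag}(\sqrt{\lambda_i})Z$, where the rows $z_i$ of $Z$ are independent $N(0,I_n)$. Its Gram matrix is
$$K=X^\top X=\sum_i\lambda_iz_iz_i^\top .$$

For a negative definite $n\times n$ matrix $w$, let $e_w=\exp(\tfrac12\operatorname{tr}w^{-1}K)$ and $\mathbb E_w[\,\cdot\,]=\mathbb E[\,\cdot\,e_w]/\mathbb Ee_w$. Under $\mathbb E_w$, the $z_i$ are independent centered Gaussians with covariances $w(w-\lambda_i)^{-1}$. Moreover,
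$$
\mathbb Ee_w=\prod_i\det(I-\lambda_iw^{-1})^{-1/2},\qquad \mathbb E_w[I-z_iz_i^\top]=\lambda_i(\lambda_i-w)^{-1}. \tag{4}
$$

Say that a complex $n\times n$ random matrix $U=U(Z)$ *represents* a rational function $M$ if $\mathbb E_wU=M(w)$ for every negative definite $w$. This relation is linear. Define the norm
$$[\![U]\!]=\sqrt n\sup_{\|\Theta\|_F=1}\|\operatorname{tr}\Theta U\|_{L^2}.$$
Then $\|\operatorname{tr}U\|_{L^2}\le[\![U]\!]$ and $\mathbb E\|U\|_F^2\le n[\![U]\!]^2$.

**Lemma 5.** *Let $I_1,\dots,I_m$ be disjoint sets of rows, with $|I_j|=p_j>k$ and $\lambda_i=t_j$ on $I_j$. For $u\in\mathbb C^m$ put*
$$
L_u(w)=\sum_j\frac{u_jt_j}{t_j-w},\qquad|u|_k^2=(n+2k)\sum_j\frac{|u_j|^2}{p_j-k}.
$$

*(a) The product $L_{u^1}\cdots L_{u^k}$ is represented by some $U$ with $[\![U]\!]\le\sqrt{6k}\prod_l|u^l|_k$.*

*(b) If a further row has eigenvalue $\tau$, then $L_{u^1}\cdots L_{u^{k-1}}/(\tau-w)$ is represented by some $U$ with $[\![U]\!]\le\tau^{-1}\sqrt{6k(n+2k)}\prod_{l<k}|u^l|_k$.*

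*In both cases $U$ is multilinear in the $u^l$ and involves only the rows mentioned.*

*Proof.* For each $(j_1,\dots,j_k)$, average $\prod_l(I-z_{i_l}z_{i_l}^\top)$ over distinct indices $i_l\in I_{j_l}$. Multiply by $\prod_lu^l_{j_l}$ and sum. By (4) and independence, the result represents the product in (a).

Each average has at least $\prod_l(p_{j_l}-k)$ terms. So the squared moduli of the coefficients sum to at most $\prod_l\sum_j|u^l_j|^2/(p_j-k)$. Now apply Lemma 4 with $d=n$ and $B=I$. For (b), take the last factor to be $\tau^{-1}(I-zz^\top)$, where $z$ is the further row. ∎

Let $y_1,\dots,y_r$ be the first $r\ge0$ rows of $X$.

**Lemma 6.** *Let $\Sigma_s$ be a $C^1$ path of positive definite matrices. Suppose that at a given $s$, a square-integrable $S=S(Z)$ satisfies*
$$
\mathbb E\big[S\,e_we^{i\sum\xi_\alpha\cdot y_\alpha}\big]=\frac d{ds}\mathbb E\big[e_we^{i\sum\xi_\alpha\cdot y_\alpha}\big]
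$$
*for all negative definite $w$ and all $\xi_1,\dots,\xi_r\in\mathbb R^n$. Then every bounded real statistic $\Phi(K,y)$ satisfies $|\frac d{ds}\mathbb E\Phi|\le\|S\|_{L^2}(\operatorname{Var}\Phi)^{1/2}$.*

*Proof.* The ordinary Gaussian score $S_0$ satisfies the same identity. By uniqueness of Fourier–Laplace transforms, $\mathbb E[S\mid K,y]=\mathbb E[S_0\mid K,y]$. Hence
$$\tfrac d{ds}\mathbb E\Phi=\mathbb E[S_0(\Phi-\mathbb E\Phi)]=\mathbb E[S(\Phi-\mathbb E\Phi)].$$
Apply the Cauchy–Schwarz inequality. ∎

We call such an $S$ a *score*. Take $r=0$ and eigenvalues moving with velocities $\dot\lambda_i$. Differentiating (4) shows:
$$
\text{if }U\text{ represents }\sum_i\frac{\dot\lambda_i}{\lambda_i-w},\text{ then }-\tfrac12\operatorname{tr}U\text{ is a score.} \tag{5}
$$

Suppose that the parameter set and the target are invariant under orthogonal transformations of the last $p-r$ coordinates. Clip an estimator to the range of the target and average it over this group. By convexity this does not increase its maximal risk, and the result is a bounded function of $(K,y)$. So Lemma 6 covers all the estimators we need to consider.

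Both lower bounds use the points
$$x_i(\theta)=\cos\frac{\theta+2\pi i}N,\qquad i=1,\dots,N,\quad0\le\theta\le\pi .$$
They are the roots of $T_N(x)=\cos\theta$, and they are simple for $0<\theta<\pi$. They satisfy
$$
\frac1N\sum_iT_k(x_i(\theta))=\begin{cases}\cos(k\theta/N)&\text{if }N\mid k,\\0&\text{otherwise.}\end{cases} \tag{6}
$$

## 4. Proof of Theorem 1

Write $\psi=\psi_{n,p}$. We have $\psi\le2$, and concavity of $x\mapsto\log(1+x\sqrt p)$ gives $\psi\ge1/(2\sqrt n)$.

### Upper bound

Fix a small universal $\delta>0$. If $\psi>\delta$ there is nothing to prove. Otherwise let $m$ be the largest odd integer not exceeding $\delta/\psi$. Then $m\asymp1/\psi$ and $m\le2\delta\sqrt n$.

Let $\kappa(y)$ be the polynomial $(T_m(y/4)/y)^4$, normalized to be a probability density on $[-1,1]$. We have $T_m(y/4)=\pm\sin(m\arcsin(y/4))$, so the normalizing integral is of order $m^3$. On the rectangle $|\operatorname{Re}y|\le2$, $|\operatorname{Im}y|\le1$, the function $\arcsin(y/4)$ is 1-Lipschitz and is real for real $y$. On that rectangle, therefore,
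$$
|\kappa(y)|\le Cm\,e^{4m|\operatorname{Im}y|}(1+m|y|)^{-4}. \tag{7}
$$

For $x\in[0,1]$ put
$$P_x(t)=\int_{-1}^{x-t}\kappa(y)\,dy,\qquad\hat F(x)=\frac1p\operatorname{tr}\hat P_x .$$
The degree of $P_x$ is at most $4m\le n/2$. Let $F$ be the distribution function of $H_\Sigma$. Then $\mathbb E\hat F$ is the distribution function of $H_\Sigma$ convolved with the density $\kappa$. By (7), $\int_0^1|\mathbb E\hat F-F|\le C/m$.

We bound the fluctuation using (3). The term $l=1$ is $\operatorname{avg}\operatorname{tr}(P_x'(\Sigma)\Delta_i)$. Its standard deviation is at most $\sqrt{2/n}\sum_j\kappa(x-\lambda_j)$, and the integral of this over $x$ is at most $p\sqrt{2/n}$.

For $l\ge2$, integrate over the rectangle with corners $-1\pm i\eta_l$ and $2\pm i\eta_l$, where $0<\eta_l\le1$. On this contour,
$$
\oint\|B\|_F^2|dw|\le\frac{Cp}{\eta_l},\qquad\int_0^1|P_x'(w)|\,dx\le Ce^{4m\eta_l},
$$
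$$
\|B\|_F^2+2l\|B\|^2\le\min\Big\{3l\|B\|_F^2,\ \frac{p+2l}{\eta_l^2}\Big\}.
$$
In (3), use the first entry of this minimum once and the second $l-2$ times. Since $(n)_l\ge(n/2)^l$,
$$
\mathbb E\int_0^1|\hat F-F|\le\frac Cm+\sqrt{\frac2n}+C\sum_{l=2}^{4m}\frac{e^{4m\eta_l}}{n\eta_l}\Big(\frac{2(p+2l)}{n\eta_l^2}\Big)^{l/2-1}. \tag{8}
$$
The first two terms are $O(\psi)$. We bound the sum in two cases, with $C$ independent of $\delta$.

*Case $p\ge n/32$.* Take $\eta_l=1$. Here $m\le C\delta\log p$, so $l\le p$. The sum is at most
$$p^{-1}\big(C(1+p/n)\big)^{2m}\le p^{-1+C\delta}\lesssim1/\log p\lesssim\psi .$$

*Case $p<n/32$.* Take $\eta_l^2=8(p+2l)/n\le1$. Here $m\le2\delta\sqrt{n/p}\,\log p$, so
$$4m\eta_l\le C\delta(1+l/p)\log p\le C\delta(\log p+l).$$
The sum is at most
$$(np)^{-1/2}p^{C\delta}\sum_le^{C\delta l}2^{2-l}\lesssim\sqrt{p/n}\;p^{-1+C\delta}\lesssim\psi .$$

Finally, choose the sorted vector $\hat\lambda\in[0,1]^p$ whose distribution function is closest to $\hat F$ in $L^1[0,1]$. Its loss is at most $2\int_0^1|\hat F-F|$.

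In the non-Gaussian model, $\operatorname{Var}(g^\top Ag)\le2K_4\|A\|_F^2$ for symmetric $A$, where $K_4\ge1$ depends on the fourth moment. This property is preserved by orthogonal transformations of $g$, so by polar decomposition we may take $S=\Sigma^{1/2}$. It says that the covariance operator of $W_i$ is at most $K_4$ times the Gaussian one. Taking tensor products, Lemma 4 holds with an extra factor $K_4^k$. The proof then goes through with $n/K_4$ in place of $n$ in (8).

### Lower bound

For bounded $p$, compare $I$ with $(1-(10\sqrt{np})^{-1})I$. The Kullback–Leibler divergence is small, so Le Cam's two-point bound gives risk $\gtrsim n^{-1/2}\gtrsim\psi$.

Now let $p$ be large. The minimax risk is nonincreasing in $n$, and $\psi\asymp1$ for $n\le\lceil\sqrt p\rceil$. So we may assume $n\ge\sqrt p$. Put
$$
\ell=\tfrac18\min\{1,\sqrt{p/n}\},\qquad\vartheta=\tfrac12\min\{1,\sqrt{n/p}\},\qquad N=1+\Big\lceil\frac{3\log p}{\log(1/\vartheta)}\Big\rceil .
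$$
Then $7\le N\le\min\{n,p/4\}$ and $\ell/N\asymp\psi$.

Let $\Sigma_\theta$ be diagonal, with $q=\lfloor p/(2N)\rfloor$ copies of each $\tau_i=1-\ell(1+x_i(\theta))/2$. Let the other eigenvalues, at least $p/2$ of them, equal $1$.

By (6), the power sums of the $\tau_i$ of degree less than $N$ do not depend on $\theta$. Thus $\sum_i\dot\tau_i(1-\tau_i)^k=0$ for $k\le N-2$. A finite geometric expansion of $1/(\tau_i-w)$ then gives
$$
\sum_i\frac{\dot\tau_i}{\tau_i-w}=\sum_i\Big(\frac{1-\tau_i}{1-w}\Big)^{N-1}\frac{\dot\tau_i}{\tau_i-w}.
$$
Apply Lemma 5(b) with $m=1$, $t_1=1$, $k=N$ and $u=1-\tau_i$. Here $|u|_N^2\le12\ell^2n/p\le\vartheta^2$, and $q\sum_i|\dot\tau_i|\le p\ell$. By (5) there is a score with
$$
\|S\|_{L^2}\le p\ell\sqrt{18Nn}\;\vartheta^{N-1}\le p^2\vartheta^{N-1}\le1/p .
$$
By Lemma 6, the laws of $K$ at $\theta=0$ and $\theta=\pi$ are within $\pi/p$ in total variation.

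The points $x_i(0)$ are cosines of even multiples of $\pi/N$, and the points $x_i(\pi)$ are cosines of odd multiples. A fixed fraction of the latter lie at distance $\gtrsim1/N$ from all of the former. Hence $W_1(H_{\Sigma_0},H_{\Sigma_\pi})\gtrsim\ell/N\asymp\psi$. This $W_1$ distance is the normalized $\ell^1$ distance between the sorted spectra. Estimators may be taken to be functions of $K$, so the two-point bound finishes the proof. ∎

## 5. Proof of Theorem 2

Constants may now depend on $c,J,H,f,\delta,\varepsilon$, but not on $n$, $\Theta$, $r$ or $N$.

Since $\partial\Omega$ is analytic, $\varphi$ extends conformally to a neighborhood of $\overline\Omega$. Put $\Omega_\rho=\varphi^{-1}(E_\rho)$ and $\Gamma_\rho=\partial\Omega_\rho$. These are defined for $\rho$ from $1$ to slightly beyond $R$. Let $D=\lceil\log^2n\rceil$.

The $f_N$ decay geometrically, so there is $A$ with $\sum_{N>A\log n}|f_N|\le n^{-2}$ for large $n$. Some fixed $N\ge1$ has $f_N\ne0$, so
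$$\sup_{N\ge1}|f_N|\min\{1,R^N/\sqrt{rn}\}\gtrsim1/n .$$
Hence only $N\le A\log n$ matters in $\Psi_n$.

### 5.1 Upper bound

Choose $R<\rho<\rho'$ so close to $R$ that $(\rho'/R)^{A\log n}\le n^{\delta/2}$. On $\Gamma_\rho$ we have $F_H\le1-2\gamma$ for some $\gamma>0$. For small $\varepsilon$ and large $n$, it follows that
$$
\|B(w)\|_F^2=\sum_i\frac{\lambda_i^2}{|\lambda_i-w|^2}\le(1-\gamma)n\qquad(w\in\Gamma_\rho,\ \Sigma\in\mathcal M_\varepsilon). \tag{9}
$$
By (2), the bounds on the terms of (1) then decay geometrically for $l\le D$. So every polynomial $P$ of degree at most $D$ satisfies
$$
\|\operatorname{tr}\Theta\hat P-\operatorname{tr}\Theta P(\Sigma)\|_{L^2}\lesssim n^{-1/2}\|\Theta\|_F\max_{\Gamma_\rho}|P|. \tag{10}
$$

Suppose first that $\Theta$ has rank at most $r$ and norm at most $\sigma$. We may assume $f_0=0$. Let $g$ be the sum of the terms $f_NT_N\circ\varphi$ with $N\le A\log n$ and $R^N\le\sqrt{rn}$. On $\Omega_{\rho'}$ we have $|T_N\circ\varphi|\le\rho'^N\le n^{\delta/2}R^N$ for these $N$.

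We use the Bernstein–Walsh theorem [13, Ch. IV]. It gives constants $C$ and $\vartheta<1$ such that any bounded holomorphic $g$ on $\Omega_{\rho'}$ is within $C\vartheta^D\sup|g|$, on $\overline{\Omega_\rho}$, of a polynomial $P$ of degree at most $D$. For our $g$ this error is at most $n^{-2}$.

Estimate the target by $\operatorname{Re}\operatorname{tr}\Theta\hat P$. Its bias is at most $r\sigma\max_J|f-P|$, and $\|\Theta\|_F\le\sigma\sqrt r$. By (10), its root mean squared error is
$$
\lesssim r\sigma\Big(n^{-2}+n^{\delta/2}\sum_{1\le N\le A\log n}|f_N|\min\Big\{1,\frac{R^N}{\sqrt{rn}}\Big\}\Big).
$$

A general $\Theta$ is a sum of $O(\log n)$ matrices, the $j$-th of rank at most $2^j$ and norm at most $\sigma_{2^j}$. Summing the estimators gives $\mathcal R(\Theta)\lesssim n^{\delta/2}(\log n)^2\Psi_n(\Theta)$.

### 5.2 Small scores

Now choose instead $1<\rho'<\rho<R$ with $(R/\rho')^{A\log n}\le n^{\delta/2}$. Let $\varepsilon>0$ be arbitrary.

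We have $F_H>1$ on the compact set $\overline{\Omega_\rho}$. By monotone convergence and compactness, this remains true when the integrand of $F_H$ is truncated at a large constant. The truncated integrand is uniformly Lipschitz in $t$. So there are $\gamma>0$ and $H'=\sum_{j=1}^mh_j\delta_{t_j}$, with distinct $t_j\in J$ and $h_j>0$, such that
$$W_1(H',H)\le\varepsilon/2,\qquad F_{H'}\ge1+2\gamma\ \text{ on }\overline{\Omega_\rho}.$$

Every matrix below has eigenvalue $t_j$ on a set $I_j$ of $p_j=h_jp+O(p/\log n)$ rows. We call these the *background* rows. All other eigenvalues will lie in $J$, so the matrices belong to $\mathcal M_\varepsilon$ for large $n$.

The next lemma is the key step. It shows that a rational function that is small on $\Gamma_\rho$ has a small representative, even if it is large near $J$.

**Lemma 7.** *Let $\tau_i\in J$ be eigenvalues of non-background rows, and let $M(w)=\sum_i\nu_i/(\tau_i-w)$. For large $n$, $M$ is represented by a matrix $U$ that involves only these rows and the background, with*
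$$[\![U]\!]\le C\max_{\Gamma_\rho}|M|+n^{-10}\sum_i|\nu_i| .$$

*Proof.* For $\tau\in\mathbb C$ define
$$
\pi_j(\tau)=\frac{p_jt_j^2|t_j-\tau|^{-2}}{\sum_lp_lt_l^2|t_l-\tau|^{-2}},\qquad u_j(\tau)=\pi_j(\tau)\frac{t_j-\tau}{t_j},\qquad v_j(\tau)=\frac{\pi_j(\tau)}{t_j}.
$$
Clearing denominators shows that the $\pi_j$ are smooth on all of $\mathbb C$. Their derivatives are bounded on $\overline{\Omega_\rho}$, uniformly in $n$. For $\tau\in\overline{\Omega_\rho}$ and $k\le D+1$,
$$
|u(\tau)|_k^2=\frac{(1+o(1))\,n}{\sum_jp_jt_j^2|t_j-\tau|^{-2}}\le\frac1{1+\gamma},\qquad|v(\tau)|_k+|\bar\partial v(\tau)|_k\le C, \tag{11}
$$
where $\bar\partial=\partial/\partial\bar\tau$.

Fix a scalar $w<0$. Since $\sum_j\pi_j=1$,
$$1-L_{u(\tau)}(w)=(\tau-w)L_{v(\tau)}(w).$$
Put $Q_\tau=L_{v(\tau)}\sum_{k<D}L_{u(\tau)}^k$, which is smooth in $\tau$. The last identity gives $\bar\partial L_u=-(\tau-w)L_{\bar\partial v}$, and hence
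$$
\frac1{\tau-w}=Q_\tau+\frac{L_{u(\tau)}^D}{\tau-w},\qquad\bar\partial Q_\tau=D\,L_{u(\tau)}^{D-1}L_{\bar\partial v(\tau)} .
$$
The second formula extends to $\tau=w$ by continuity.

Apply the Cauchy–Pompeiu formula on $\Omega_\rho$ to $\tau\mapsto Q_\tau(w)$ at each $\tau_i$. Multiply by $\nu_i$ and sum. With $dA$ denoting area measure, we get
$$
\begin{aligned}
M(w)={}&-\frac1{2\pi i}\oint_{\Gamma_\rho}M(\tau)Q_\tau(w)\,d\tau\\
&+\frac D\pi\int_{\Omega_\rho}M(\tau)L_{u(\tau)}^{D-1}(w)L_{\bar\partial v(\tau)}(w)\,dA(\tau)+\sum_i\nu_i\frac{L_{u(\tau_i)}^D(w)}{\tau_i-w}.
\end{aligned}
$$
This identity extends to negative definite matrices $w$ by diagonalization.

Represent each product on the right by Lemma 5, and use (11). The first term has norm at most
$$C\max_{\Gamma_\rho}|M|\sum_{k\ge0}\sqrt{k+1}\,(1+\gamma)^{-k/2}\lesssim\max_{\Gamma_\rho}|M| .$$
Since $\int_{\Omega_\rho}|M|\,dA\lesssim\sum_i|\nu_i|$, the other two terms have norm at most $Cn(1+\gamma)^{-D/2}\sum_i|\nu_i|$. This is at most $n^{-10}\sum_i|\nu_i|$ for large $n$. ∎

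### 5.3 Lower bound for the identity and for projections

Fix $1\le N\le A\log n$ and $1\le r\le p/\log^2n$. Let $\Pi$ be the projection onto the first $r$ coordinates. We show that for every real $\beta$,
$$
\min\{\mathcal R(I),\ \mathcal R(\Pi+\beta I)\}\gtrsim r|f_N|\min\Big\{1,\frac{\rho'^N}{\sqrt{rn}}\Big\}. \tag{12}
$$

The bias and the standard deviation of an estimator are both at most its root mean squared error. So Lemma 6 gives the following for a target $T$, along any path in $\mathcal M_\varepsilon$ with parameter interval of length at most $\pi$:
$$
|T(\Sigma_{\rm end})-T(\Sigma_{\rm start})|\le\mathcal R\cdot\big(2+\pi\sup\|S\|_{L^2}\big). \tag{13}
$$
By continuity, it suffices to have scores at interior points of the path.

Put $\tau_i(\theta)=\varphi^{-1}(x_i(\theta))$ and $h(\theta)=N^{-1}\sum_if(\tau_i(\theta))$. By (6),
$$f_N=\frac2\pi\int_0^\pi h(\theta)\cos\theta\,d\theta .$$
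Hence there are $\theta_0,\theta_1\in[0,\pi]$ with $|h(\theta_1)-h(\theta_0)|\ge|f_N|$.

Let $m_\theta(w)=\sum_i\dot\tau_i/(\tau_i-w)$, and note that $\sum_i|\dot\tau_i|\le C$. Differentiating $T_N(\varphi(\tau_i))=\cos\theta$ gives $\dot\tau_i=-\sin\theta/(T_N\circ\varphi)'(\tau_i)$. So for $0<\theta<\pi$ and $w$ outside $\Gamma_{\rho'}$, the residue theorem gives
$$
m_\theta(w)=\frac{\sin\theta}{2\pi i}\oint_{\Gamma_{\rho'}}\frac{dz}{(T_N(\varphi(z))-\cos\theta)(w-z)} .
$$
On $\Gamma_{\rho'}$ we have
$$|T_N\circ\varphi-\cos\theta|=\frac{|\zeta^N-e^{i\theta}|\,|\zeta^N-e^{-i\theta}|}{2\rho'^N}\gtrsim\rho'^N .$$
Therefore
$$
|m_\theta|+|\partial_wm_\theta|\lesssim\rho'^{-N}\quad\text{on }\Gamma_\rho. \tag{14}
$$

**The identity: move the eigenvalues.** Let $\Sigma_\theta$ be diagonal, consisting of the background and $r$ copies of each $\tau_i(\theta)$. Between $\theta_0$ and $\theta_1$, the target $\operatorname{tr}f(\Sigma_\theta)$ changes by at least $rN|f_N|$. By (5), (14) and Lemma 7, there is a score with $\|S\|_{L^2}\lesssim r\rho'^{-N}+1$. Since $r\lesssim\sqrt{rn}$, inequality (13) gives (12) for $\mathcal R(I)$.

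**Projections: rotate the eigenvectors.** Take $r$ disjoint blocks of $2N+2$ coordinates, where block $\alpha$ contains coordinate $\alpha$. For $0\le s\le1$, let $\Sigma_s$ equal $O_s\operatorname{diag}(\lambda_k)O_s^\top$ on each block. Here $O_s$ is orthogonal with first row $(\sqrt{\mu_k})_k$, where:

| eigenvalue $\lambda_k$ | weight $\mu_k$ |
|---|---|
| $b$, for $k=1,2$ | $1/4$ |
| $\tau_i(\theta_0)$, for $i\le N$ | $(1-s)/(2N)$ |
| $\tau_i(\theta_1)$, for $i\le N$ | $s/(2N)$ |

A Householder reflection gives such an $O_s$ that is continuous on $[0,1]$ and smooth on $(0,1)$. On the remaining coordinates $\Sigma_s$ is a fixed diagonal matrix. It consists of the background and one spare copy of each $\tau_i(\theta_0)$ and $\tau_i(\theta_1)$.

The spectrum does not depend on $s$. So $\operatorname{tr}(\Pi+\beta I)f(\Sigma_s)$ changes by $\frac r2|h(\theta_1)-h(\theta_0)|\ge\frac r2|f_N|$, and $\mathbb Ee_w$ is constant.

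The $\alpha$-th row of $X$ is $y_\alpha=\sum_k\sqrt{\mu_k\lambda_k}\,z_{\alpha k}$. Hence
$$
\chi_s:=\mathbb E_we^{i\sum\xi_\alpha\cdot y_\alpha}=\exp\Big(-\frac12\sum_{\alpha,k}\mu_k\lambda_k\,\xi_\alpha^\top w(w-\lambda_k)^{-1}\xi_\alpha\Big).
$$
Use $\lambda w/(w-\lambda)=w^2/(w-\lambda)-w$ and $\sum_k\dot\mu_k=0$. This gives
$$
\dot\chi_s=-\frac{\chi_s}{4N}\sum_\alpha\xi_\alpha^\top w^2g(w)\xi_\alpha, \tag{15}
$$
where
$$
g(w)=\sum_i\Big(\frac1{w-\tau_i(\theta_1)}-\frac1{w-\tau_i(\theta_0)}\Big)=\int_{\theta_0}^{\theta_1}\partial_wm_\theta(w)\,d\theta .
$$

Put $M(w)=(w-b)^2g(w)$. Since $g=O(w^{-2})$ at infinity, $M$ is a constant $M(\infty)$ plus simple poles whose residues have total size $O(N)$. By (14) and the maximum principle outside $\Gamma_\rho$,
$$|M(\infty)|\le\max_{\Gamma_\rho}|M|\lesssim\rho'^{-N}.$$
Apply Lemma 7 to $M-M(\infty)$, using the spare rows, and add $M(\infty)I$. This gives a matrix $U$ that represents $M$, is independent of all the $z_{\alpha k}$, and satisfies
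$$\mathbb E\|U\|_F^2\lesssim n(\rho'^{-N}+n^{-9})^2 .$$

Define
$$S=\frac1{bN}\sum_{\alpha=1}^rz_{\alpha1}^\top Uz_{\alpha2}.$$
A centered Gaussian vector $z$ with covariance $V$ satisfies $\mathbb E[ze^{i\xi\cdot z}]=iV\xi\,\mathbb Ee^{i\xi\cdot z}$. Applying this to $z_{\alpha1}$ and $z_{\alpha2}$ gives
$$
\mathbb E_w\big[z_{\alpha1}^\top Uz_{\alpha2}\,e^{i\sum\xi_{\alpha'}\cdot y_{\alpha'}}\big]=-\frac b4\,\chi_s\,\xi_\alpha^\top w^2(w-b)^{-2}M(w)\xi_\alpha .
$$
Comparing with (15) shows that $S$ is a score. Its summands are orthogonal, so
$$\|S\|_{L^2}=\frac{(r\,\mathbb E\|U\|_F^2)^{1/2}}{bN}\lesssim\sqrt{rn}\,\rho'^{-N}+1 .$$
Now (13) gives (12) for $\mathcal R(\Pi+\beta I)$.

### 5.4 General weights

The function $\mathcal R$ is a seminorm in $\Theta$. It is invariant under orthogonal conjugation, because $\mathcal M_\varepsilon$ is. So averaging $\Theta$ over conjugations cannot increase $\mathcal R$.

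Fix $r_0\le p$, and let $r=\min\{\lceil r_0/2\rceil,\lfloor p/\log^2n\rfloor\}$. Some $r$ eigenvalues of $\Theta$ have the same sign and modulus at least $\sigma_{r_0}$. After a rotation, their eigenvectors are the first $r$ coordinate vectors.

Averaging $\Theta$ over $O(r)\times O(p-r)$ gives $\alpha\Pi+\beta(I-\Pi)$ with $|\alpha|\ge\sigma_{r_0}$. Averaging over $O(p)$ gives $\bar\beta I$, where $\bar\beta$ lies between $\alpha$ and $\beta$. Thus $|\alpha-\beta|+|\bar\beta|\ge\sigma_{r_0}$, and one of these two terms is at least $\sigma_{r_0}/2$. In either case (12) gives
$$
\mathcal R(\Theta)\gtrsim\frac{r_0\sigma_{r_0}}{\log^2n}\,|f_N|\min\Big\{1,\frac{\rho'^N}{\sqrt{r_0n}}\Big\}.
$$
Maximize over $r_0$ and $N\le A\log n$, and use $\rho'^N\ge n^{-\delta/2}R^N$. This proves Theorem 2. ∎

## 6. Proof of Corollary 3

**Part 1.** A Chebyshev series extends holomorphically to $E_R$ exactly when $\limsup|f_N|^{1/N}\le1/R$. Under either hypothesis, uniformly in $r\le p$,
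$$\sup_{N\ge1}|f_N|\min\{1,R^N/\sqrt{rn}\}=(rn)^{-\omega/2}n^{o(1)}.$$
For the lower estimate, take $R^N\asymp\sqrt{rn}$ if $\omega<1$, and take a fixed $N$ with $f_N\ne0$ if $\omega=1$.

Thus $\Psi_n=n^{-\omega/2+o(1)}\max_rr^{1/q}\sigma_r$, where $q=2/(2-\omega)$. The last maximum lies between $(1+\log p)^{-1/q}\|\Theta\|_q$ and $\|\Theta\|_q$.

**Part 2.** For every $H$ we have $F_H(0)=c$. If $c\le1$, then $0\notin\Omega$, so both functions are holomorphic on the simply connected domain $\Omega$.

If $c>1$, then $0\in\Omega\setminus J$. Put $x_0=\varphi(0)$ and $\rho_0=|\zeta(0)|\in(1,R)$. Up to a function holomorphic on $E_R$, the function $f\circ\varphi^{-1}$ is a nonzero multiple of $1/(x-x_0)$ or of $\log(1-x/x_0)$. The Chebyshev coefficients of these functions have modulus proportional to $\rho_0^{-N}$ and $\rho_0^{-N}/N$, respectively. So $\omega=\log\rho_0/\log R$. This is the value at $0$ of $\log|\zeta|/\log R$, which is the stated harmonic measure.

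**Part 3.** Sufficiency follows from Part 1. For necessity, note that the proof of (12) uses only continuity of $f$, and works for any fixed $A$ and $\varepsilon$.

If $f$ does not extend to $\Omega$, then $|f_N|\ge R^{-\omega N}$ for some $\omega<1$ and infinitely many $N$. Take $n=\lceil R^N\rceil$ and $r=\lfloor p/\log^2n\rfloor$ in (12). For any $\delta>0$ this gives $\mathcal R(I)\ge n^{1-\omega-\delta}$ for infinitely many $n$.

**Part 4.** For $H=\delta_b$, the domain $\Omega$ is the disc $|w-b|<b\sqrt c$, which contains $J$. If $|w-b|\ge b$ and $t\in J$, then
$$|w-t|\ge|w-b|-(b-t)\ge\frac tb|w-b| .$$
So (9) holds for every $\Sigma$ with spectrum in $J$. This was the only use of $\varepsilon$ in the upper bound. The lower bound can only increase when the class is enlarged. ∎
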